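# Solidity of $L(\mathrm{SL}_3(\mathbb Z))$ and a rank obstruction for embeddings of lattice factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the von Neumann algebra of a lattice $\Gamma<\mathrm{SL}_3(\mathbb R)$ is solid if and only if $\Gamma$ does not contain $\mathbb Z\times\mathbb F_2$. In particular, $L(\mathrm{SL}_3(\mathbb Z))$ is solid. It follows that solidity, unlike membership in Ozawa's class $\mathcal S$, is not a measure equivalence invariant. It is not a quasi-isometry invariant either. We also prove that real rank is monotone under embeddings of lattice von Neumann algebras, with no assumption on the index. Thus $L(\mathrm{SL}_n(\mathbb Z))$ embeds in $L(\mathrm{SL}_m(\mathbb Z))$ only if $n\le m$.

## 1. Introduction

A finite von Neumann algebra $M$ is *solid* if $A'\cap M$ is amenable for every diffuse subalgebra $A\subset M$. Ozawa proved that $L\Gamma$ is solid when $\Gamma$ belongs to the class $\mathcal S$ of bi-exact groups [Oz1, Oz2]. This class is closed under subgroups. It contains the amenable groups, the discrete subgroups of rank one simple Lie groups, and $\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z)$ [BO, Oz3]. Sako proved that $\mathcal S$ is invariant under measure equivalence [Sa]. His theorem implies that no lattice in $\mathrm{SL}_3(\mathbb R)$ belongs to $\mathcal S$, so Ozawa's criterion does not apply to these groups.

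**Theorem A.** *Let $\Gamma<\mathrm{SL}_3(\mathbb R)$ be a lattice. Then $L\Gamma$ is solid if and only if $\Gamma$ has no subgroup isomorphic to $\mathbb Z\times\mathbb F_2$. In particular, $L(\mathrm{SL}_3(\mathbb Z))$ is solid, and all its nonamenable subfactors are prime.*

**Corollary B.** *There are cocompact lattices $\Gamma_1,\Gamma_2<\mathrm{SL}_3(\mathbb R)$ such that $L\Gamma_1$ is solid and $L\Gamma_2$ is not. Hence solidity of the group factor is invariant neither under measure equivalence nor under quasi-isometry.*

**Theorem C.** *Let $\Gamma$ be a lattice in a connected noncompact simple Lie group $G$, and let $\Lambda$ be a discrete subgroup of a connected semisimple Lie group $H$. Assume that $G$ and $H$ have finite center. If there is a nonzero $*$-homomorphism $C^*_r\Gamma\to M_k(L\Lambda)$ for some $k$, then*
$$\operatorname{rank}_{\mathbb R}G\le \operatorname{rank}_{\mathbb R}H.$$
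*In particular, for $n>m\ge2$, $L(\mathrm{PSL}_n(\mathbb Z))$ embeds in no finite amplification of $L(\mathrm{PSL}_m(\mathbb Z))$.*

### Previous results

Ding and Peterson showed that bi-exactness of $\Gamma$ depends only on $L\Gamma$, and they constructed solid algebras that are not bi-exact [DP]. Whether a *group* outside $\mathcal S$ can have a solid algebra was asked in [Pe]. Wang recently constructed such groups from wreath products [Wa].

A preprint of Rădulescu [Ra] announced the Akemann–Ostrand property for $\mathrm{SL}_3(\mathbb Z)$, which would imply solidity. To my knowledge that claim has not been confirmed. The later paper of Bassi and Rădulescu [BR] proves temperedness for part of the boundary, and [Pe] lists the question above as open. We do not use [Ra], and we do not prove the Akemann–Ostrand property.

Theorem C is classical when $H$ has rank one [CJ, CH]. Its analogue for measurable cocycles follows from Zimmer's superrigidity theorem [Zi]. The recent preprints [OAI] classify isomorphisms and finite-index bimodules for factors of property (T) lattices. Theorems A and C concern subalgebras of arbitrary index, which that classification does not cover.

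### Method

A diffuse subalgebra with relative commutant $N$ produces an $N$-central vector at infinity in $\ell^2\Gamma$. As in [BIP, BR], we decompose this vector over flag manifolds. The part over the full flag manifold is handled by amenability. The difficulty lies over the projective plane and its dual, and we resolve it with two new results.

1. A nonatomic quasi-invariant measure on $\mathbb P^2$ either lifts equivariantly to flags or has dimension two along a sequence of scales (Theorem 3.1).
2. In dimension two, the boundary bimodule has a spectral gap, although the action need not be amenable (Corollary 4.2).

Only atoms remain, and they force $N$ into the algebra of a point or line stabilizer.

The first result uses tangent measures in the spirit of Furstenberg and Hochman [Ho]. It resembles the rigidity theorems of [BQ, BRH], but assumes no stationarity. The second borrows the idea of cutting group elements at an intermediate point from the proofs of property (RD) in [RRS, La]. It also uses the spectral radius argument of [CHH] and Ozawa's use of local reflexivity [Oz1]. Theorem C is proved by counting divergent Cartan gaps. Such a count also appears, for finite-index bimodules, in [OAI].

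Logarithms are to base $2$.

## 2. Boundary bimodules

Let $H$ be a connected semisimple Lie group with finite center and maximal compact subgroup $K$. Let $\Delta$ be a set of simple restricted roots. Let $P_I$, $I\subset\Delta$, be the standard parabolic subgroups, with $P_\emptyset$ minimal and $P_\Delta=H$. Put
$$\mathcal F=H/P_\emptyset,\qquad \mathcal Y=\bigsqcup_I H/P_I .$$
For $y\in H/P_I$, let $\mathcal F_y$ be the fiber of $\mathcal F\to H/P_I$ over $y$.

Let $m$ be the $K$-invariant probability measure on $\mathcal F$. The Furstenberg compactification $\overline X$ is the closure of $Hm$ in $\operatorname{Prob}(\mathcal F)$. We recall its structure [GJT]. It is the disjoint union of the orbits $W_I=Hm_I$, where $m_I$ is the $(K\cap P_I)$-invariant probability measure on $P_I/P_\emptyset$. Moreover $\overline{W_I}=\bigcup_{J\subset I}W_J$. There is thus an equivariant Borel map $\pi:\overline X\to\mathcal Y$ such that each $w\in\overline X$ is a smooth positive density on $\mathcal F_{\pi(w)}$.

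Let $\Lambda<H$ be discrete and put $M=L\Lambda$. A *boundary bimodule* is a Hilbert space with the following data:

- commuting unitary representations $\lambda,\rho$ of $\Lambda$, each weakly contained in the regular representation;
- a spectral measure on $\overline X$, covariant for $\lambda$, such that $1_Z:=1_{\pi^{-1}(Z)}$ commutes with $\rho$ for every Borel set $Z\subset \mathcal Y$.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

**Lemma 2.1.** *For any Hilbert space $\mathcal H_0$, the ultrapower $(\mathcal H_0\otimes\ell^2\Lambda)^{\mathcal U}$ is a boundary bimodule. Here $\lambda,\rho$ are the regular representations, and $f\in C(\overline X)$ acts as multiplication by $x\mapsto f(xm)$.*

*Proof.* Only commutation with $\rho$ needs proof. Fix $h\in\Lambda$ and choose $C$ with $C^{-1}m\le hm\le Cm$. The map $x\mapsto(xm,xhm)$ defines a spectral measure on $\overline X\times\overline X$. Its marginals are the given spectral measure and its conjugate by $\rho_h$. It is supported on the closed set $\{(w,w'):C^{-1}w\le w'\le Cw\}$. On this set $w$ and $w'$ have the same support, so $\pi(w)=\pi(w')$. ∎

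We use the following standard facts about normal parts. Suppose that a weakly dense unital $*$-subalgebra $\mathcal A$ of a von Neumann algebra $\mathcal M$ is represented on a Hilbert space. Call a vector *normal* if its vector functional extends normally to $\mathcal M$. The normal vectors form a closed subspace whose projection is central in $\mathcal A''$. On this subspace the representation extends normally to $\mathcal M$. Extending by zero gives a normal homomorphism $\mathcal M\to\mathcal A''$. Bounded intertwiners for $\mathcal A$ also intertwine these extensions.

A vector is *binormal* if it is normal for both $\lambda$ and $\rho$. For such a vector $\zeta$ we write $x\zeta y$ for the actions of $x,y\in M$. For contractions $x_1,\dots,x_r\in M$, put
$$\kappa(x)=\Big\|\frac1r\sum_i x_i\otimes\overline{x_i}\Big\|_{\min}.$$

The action $\Lambda\curvearrowright\mathcal F$ is topologically amenable. Hence $\Lambda$ is exact, and every covariant representation of $(C(\mathcal F),\Lambda)$ generates an injective von Neumann algebra [BO, Chapters 4, 5 and 9].

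**Lemma 2.2.** *Suppose that a boundary bimodule admits a unital completely positive map $\Phi:C(\mathcal F)\to\rho(\Lambda)'$ that is equivariant for $\lambda$. Then every binormal vector $\zeta$ satisfies*
$$\Big|\frac1r\sum_i\langle x_i\zeta,\zeta x_i\rangle\Big|\le\kappa(x)\|\zeta\|^2 .$$

*Proof.* On the Stinespring space $C(\mathcal F)\otimes_\Phi\mathcal H$, let $\lambda$ act diagonally and let $\rho$ act on the second factor. The algebra $\mathcal R$ generated by $C(\mathcal F)$ and $\lambda(\Lambda)$ is injective. Therefore multiplication on $\mathcal R\odot\mathcal R'$ is continuous for the minimal norm [BO]. The left action of $M$ lies in $\mathcal R$, and the right action lies in $\mathcal R'$. Apply this to the vector $1\otimes\zeta$. ∎

For $H=\mathrm{SL}_3(\mathbb R)$, the space $\mathcal Y$ consists of a point, $\mathcal F$, the projective plane $\mathbb P^2$ and its dual. We denote the stratum over $\mathbb P^2$ by $W$. A point of $W$ is a point $p\in\mathbb P^2$ together with a Euclidean norm on $\mathbb R^3/p$, taken up to scale.

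## 3. Quasi-invariant measures on the projective plane

**Theorem 3.1.** *Let $\Gamma<\mathrm{SL}_3(\mathbb R)$ be countable, and let $\mu$ be a nonatomic quasi-invariant probability measure on $\mathbb P^2$. There are disjoint invariant Borel sets $Z_1,Z_2$, with conull union, such that:*

1. *there is an equivariant Borel map $Z_1\to\operatorname{Prob}(\mathcal F)$;*
2. *there is a sequence $r_j\to0$ with $\log\mu(B(p,r_j))/\log r_j\to2$ for almost every $p\in Z_2$.*

*Proof.* Remove a line of measure zero and regard $\mu$ as a measure on $\mathbb R^2$. Let $B$ be the closed unit disc.

We will use the following covering estimate. If $\nu$ is a probability measure and $C_1\subset kC_2$ are symmetric convex bodies, with $k\ge1$, then
$$\int\frac{\nu(p+C_1)}{\nu(p+C_2)}\,d\nu(p)=O(k^2).\tag{3.1}$$
To see this, tile the plane by parallelograms $Q$ comparable to $C_2$ and satisfying $Q-Q\subset C_2$. For $p\in Q$, the denominator is at least $\nu(Q)$. The numerator is at most the mass of $O(k^2)$ tiles near $Q$. Summing over $Q$ gives (3.1).

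Consequently, for comparable bodies, the logarithms of these ratios are bounded in $L^2(\nu)$, uniformly in $\nu$. The same argument and Jensen's inequality show that, for compactly supported $\nu$, the entropy of a grid with cells comparable to $C$ is $-\int\log\nu(p+C)\,d\nu+O(1)$.

**Step 1: averaging over scales.** For $g\in\mathrm{GL}_2(\mathbb R)$ put
$$h_p(t)=-\log\mu(p+2^{-t}B),\qquad f_t(p,g)=\log\frac{\mu(p+2^{-t}B)}{\mu(p+2^{-t}gB)}.$$
For almost every $p$ we have $\limsup h_p(t)/t\le2$. By (3.1) and Borel–Cantelli, we also have $h_p(t+1)-h_p(t)=o(t)$.

Suppose we are given countably many families $(\varphi_t)_{t\geq 0}$, each bounded in $L^2(\mu)$. Weak compactness, Mazur's lemma and a diagonal argument give probability measures $\omega_j$ on $[0,\infty)$ such that all the limits
$$\operatorname{Av}\varphi_t(p)=\lim_j\int\varphi_t(p)\,d\omega_j(t)$$
exist almost everywhere and in $L^2$. Each $\omega_j$ is a finite convex combination of uniform distributions on intervals $[0,T]$ with $T\ge j$. In particular, the $\omega_j$ are asymptotically translation invariant in total variation. We make this choice for the families $f_t(\cdot,g)$ with $g$ rational, and for the countably many bounded families used in Step 2.

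Put $\Psi_p(g)=\operatorname{Av}f_t(p,g)$ and $d(p)=\Psi_p(\frac12 I)$. The mean of $f_t(p,2^{-s}g)-f_t(p,g)$ over $[0,T]$ telescopes to $s\,h_p(T)/T+o(1)$. Also, $f_t(p,g)$ is monotone in the ellipse $gB$. It follows that, for almost every $p$, the limit $\Psi_p(g)$ exists for all $g$, that $0\le d(p)\le2$, and that
$$\Psi_p(2^{-s}g)=\Psi_p(g)+s\,d(p),\qquad gB\subset g'B\ \Rightarrow\ \Psi_p(g)\ge\Psi_p(g').\tag{3.2}$$

Let $\gamma\in\Gamma$ have derivative $A$ at $p$. For small $r$, the ellipse $\gamma p+rAgB$ lies between the two sets $\gamma(p+(1\pm\varepsilon)rgB)$. Apply the Besicovitch differentiation theorem to the Radon–Nikodym derivative of $\gamma$, for each rational shape of ellipse. Averaging and letting $\varepsilon\to0$ gives, almost everywhere,
$$\Psi_{\gamma p}(Ag)-\Psi_{\gamma p}(A)=\Psi_p(g).\tag{3.3}$$
In particular, $d$ is invariant.

Let $Z_2=\{d=2\}$. On $Z_2$, the chosen convex combinations of the bounded functions $(2-h_p(T)/T)^+$ tend to zero. So there are $T_j\to\infty$ along which these functions tend to zero in $L^1(Z_2)$. Passing to a subsequence proves (2).

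Let $Z_1\subset\{d<2\}$ be an invariant set of maximal measure satisfying (1). Suppose, for a contradiction, that $Z=\{d<2\}\setminus Z_1$ has positive measure.

**Step 2: flat scales are rare on $Z$.** Call $t$ *$k$-flat at $p$* if
$$\mu(B(p,2^{k-t}))\le(1+1/k)\,\mu(B(p,2^{-k-t})).$$
Let $m_{p,t}$ be the image of the normalized restriction of $\mu$ to $B(p,2^{-t})$ under the map $q\mapsto(p,\text{line }pq)\in\mathcal F$. This is defined because $\mu$ has no atoms. Testing against a countable dense subset of $C(\mathcal F)$, define
$$m_p^k=\operatorname{Av}\big(1_{\{t\text{ is }k\text{-flat at }p\}}\,m_{p,t}\big).$$
These measures decrease with $k$. Let $m_p$ be their limit, and let $\phi_k(p)$ be the mass of $m_p^k$.

Fix $\gamma$, and let $p$ be a Lebesgue point of its Radon–Nikodym derivative at which that derivative is positive. Take $2^k$ larger than the local Lipschitz constants of $\gamma^{\pm1}$. If $t$ is large and $2k$-flat at $p$, then it is $k$-flat at $\gamma p$, and $\|\gamma m_{p,t}-m_{\gamma p,t}\|=O(1/k)$. Indeed, after pulling back by $\gamma$, all the sets involved lie between the two balls $B(p,2^{\pm2k-t})$.

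Hence $\gamma m_p\le m_{\gamma p}$. The same argument for $\gamma^{-1}$ gives equality. Where $m_p\neq0$ we may normalize it, so maximality of $Z_1$ implies
$$\phi_k(p)\downarrow0\quad\text{for almost every }p\in Z.\tag{3.4}$$

**Step 3: three exceptional directions.** Let $E$ be a bounded set of positive measure, and let $\nu$ be the normalized restriction of $\mu$ to $E$. Let $\mathcal D$ be the unit square grid. The density theorem and the consequences of (3.1) give
$$\int\Psi_p(g)\,d\nu(p)=\int\big[H_\nu(2^{-t}g\mathcal D)-H_\nu(2^{-t}\mathcal D)\big]\,d\omega_j(t)+O(1)+o_{j\to\infty}(1).\tag{3.5}$$
The constant in $O(1)$ is absolute. Both errors are uniform over translations of the grids.

The centered ellipses of area $\pi$ form a hyperbolic plane, whose boundary is the set of directions. By (3.2), $\Psi_p$ is Lipschitz on this plane, with an absolute constant. Along a geodesic it has the form
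$$\psi(s)=\Psi_p\big(g\operatorname{diag}(2^{-s},2^s)\big).$$

Let $L$ be a positive integer. The grids with sides $(2^{-L},2^L)$ and $(2^L,2^{-L})$ have as their join the square grid of side $2^{-L}$. Both refine the square grid of side $2^L$. Submodularity of entropy, (3.5) and (3.2) give
$$\int[\psi(L)+\psi(-L)-2\psi(0)]\,d\nu\ge-C.$$
Since $E$ is arbitrary, the inequality holds pointwise almost everywhere. After enlarging $C$, the Lipschitz property extends it to all $g$ and all real $L$.

Thus, on any geodesic segment, $\Psi_p$ exceeds the larger endpoint value by at most $C$. To see this, apply the inequality at a maximum point, with $L$ the parameter distance to the nearer endpoint.

Let $\Theta_p$ be the set of directions $\theta$ such that $\Psi_p$ is bounded above on rays toward $\theta$. It is equivariant by (3.3).

- If $\Theta_p$ has one or two points, it carries a canonical probability measure.
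- If $\Theta_p$ is empty, the bound on segments shows that all sublevel sets of $\Psi_p$ are bounded. We then take the visual measure from the circumcenter of the set of minima.

Directions at $p$ are flags based at $p$. Both constructions are measurable and equivariant. By maximality of $Z_1$, we conclude that $|\Theta_p|\ge3$ almost everywhere on $Z$.

**Step 4: almost independence.** Choose three distinct points of $\Theta_p$ measurably. Using (3.4), choose constants $c>0$, $k$, $C_0$ and a bounded set $E_0\subset Z$ of positive measure on which
$$d\le2-4c,\qquad\phi_k\le c,$$
and on which $\Psi_p\le C_0$ along the three chosen rays from $B$. Let $(\theta_1,\theta_2,\theta_3)$ be a triple of distinct directions in the essential range of the chosen triples on $E_0$. Choose linear forms $X_i$ with kernels $\theta_i$ and with $X_3=X_1+X_2$.

For each $n$, put $L=n^2$. There is a set $E_n\subset E_0$ of positive measure on which $\Psi_p\le C_0+1$ at the three ellipses with semiaxes $2^{\pm L/2}$ and long axes $\theta_i$. Let $\nu_n$ be the normalized restriction of $\mu$ to $E_n$, and put $d_n=\int d\,d\nu_n$.

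Let $X_i^t$ be the partition by intervals of length $2^{-t}$ in the variable $X_i$, with any fixed origin. For $i\ne i'$, consider the conditional mutual information for $\nu_n$,
$$I_{t,L}=I\big(X_i^{t+L};X_{i'}^{t+L}\mid X_i^t\vee X_{i'}^t\big).$$
Apply (3.5) and (3.2). For large $j$, after averaging against $\omega_j$ and conditioning on $X_i^t\vee X_{i'}^t$:

- each of $X_i^{t+L}$ and $X_{i'}^{t+L}$ has entropy at most $d_nL/2+O(1)$;
- their join has entropy $d_nL+O(1)$.

The constants do not depend on $n$. Thus $\int I_{t,L}\,d\omega_j=O(1)$. The chain rule gives $I_{t,a+b}\ge I_{t,a}+I_{t+a,b}$ for positive integers $a,b$, and we have $0\le I_{t,n}\le n$.

We can therefore choose $j(n)\ge n$ so that the following statements hold when $(p,t)$ has law $\nu_n\times\omega_{j(n)}$.

- **(a)** $\mathbb E I_{t,n}=O(1/n)$, for all three pairs and all origins of the grids.
- **(b)** The variable $b_n(p,t)=\log[\nu_n(B(p,2^{-t}))/\nu_n(B(p,2^{-t-1}))]$ has mean at most $2-4c+1/n$.
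- **(c)** The probability that $t$ is $(k+1)$-flat at $p$ for $\nu_n$ is at most $c+1/n$.

For (b) and (c) we used the density theorem once more.

**Step 5: a tangent measure.** Consider the random measures
$$\chi_n=\nu_n(p+2^{-t}\,\cdot\,)\big/\nu_n(B(p,2^{-t})).$$
By (3.1), $\log\chi_n(rB)$ is bounded in $L^2$ for each $r>0$. So a subsequence converges in law, for the vague topology, to a random Radon measure $\chi$ with $0\in\operatorname{supp}\chi$.

We claim that $\chi$ is almost surely a product measure in each coordinate system $(X_i,X_{i'})$. Fix $f,f',g,g'\in C_c(\mathbb R)$ and an integer $l$. Choose the origin of the grids independently and uniformly in a fixed square. Let $Q$ be the cell of $X_i^{t-l}\vee X_{i'}^{t-l}$ containing $p$, rescaled as in the definition of $\chi_n$. With probability $1-O(2^{-l})-o(1)$, it contains the supports of the four tensor products below.

By (a), Pinsker's inequality and asymptotic translation invariance, the normalized restriction of $\chi_n$ to $Q$, viewed at resolution $2^{l-n}$, is asymptotically a product. More precisely, its total variation distance from the product of its marginals tends to zero in probability. The masses $\chi_n(Q)$ are tight. Letting $n\to\infty$ and then $l\to\infty$, we obtain
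$$\chi(f\otimes g)\,\chi(f'\otimes g')=\chi(f\otimes g')\,\chi(f'\otimes g)$$
almost surely. This proves the claim.

Write $\chi=\alpha\otimes\beta$ in the coordinates $(X_1,X_2)$. Since $\chi$ is also a product in $(X_1,X_1+X_2)$, the translates of $\beta$ by points of $\operatorname{supp}\alpha$ are all proportional. So the closed group of translations preserving $\beta$ up to a scalar contains $\operatorname{supp}\alpha-\operatorname{supp}\alpha$. The same holds with $\alpha$ and $\beta$ exchanged.

If $\operatorname{supp}\alpha$ is not discrete, the first group is $\mathbb R$, so $\beta$ has an exponential density. Then the second group is $\mathbb R$, and $\alpha$ has an exponential density too. By symmetry, there are only two possibilities: $\chi$ has discrete support, or it has a positive continuous density.

Let $q$ be the probability of the first case. In that case $0$ is an isolated atom. Let $n\to\infty$ and then $l\to\infty$. In the first case, $t+l$ is $(k+1)$-flat with probability tending to one. In the second case, $b_n(p,t+l)\to2$ in probability. For fixed $l$, the laws of $(p,t)$ and $(p,t+l)$ are asymptotically equal, and $b_n$ is bounded in $L^2$.

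Thus (c) gives $q\le c$, while (b) gives $2(1-q)\le2-4c$, that is, $q\ge2c$. This is a contradiction. ∎

## 4. Spectral gap in dimension two

Let $\Gamma<G=\mathrm{SL}_3(\mathbb R)$ be a lattice, and let $B$ now be the unit ball of $\mathbb R^3$. We represent points of $\mathbb P^2$ by unit vectors. Put
$$\Gamma_R=\{\gamma\in\Gamma:\|\gamma\|\,\|\gamma^{-1}\|\le R\},\qquad R\ge2.$$

Fix a compact set $W_0\subset W$. In this section, constants depend only on $\Gamma$ and $W_0$. A *body* is a symmetric convex body in $\mathbb R^3$. We write $D\approx D'$ if $C^{-1}D\subset D'\subset CD$. By John's theorem, every body is equivalent in this sense to an ellipsoid. The *eccentricity* of a body is its circumradius divided by its inradius.

We need two counting facts.

**(F1)** For any body $D$ and any $\ell\geq1$, there are $O(\ell^2\log 2\ell)$ elements $\alpha\in\Gamma$ for which $\alpha D$ has eccentricity $O(\ell)$.

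Indeed, we may take $D=hB$ with $h\in G$. For a small identity neighborhood $O$, the sets $O\alpha h$ are disjoint. They lie in $\{g:\|g\|\|g^{-1}\|\lesssim\ell\}$. This set has volume $O(\ell^2\log2\ell)$, because the Haar density in Cartan coordinates is $O(\|g\|^2\|g^{-1}\|^2)$.

**(F2)** There are $O((\log R)^C)$ bodies $D_k$ such that every body $D$ with $R^{-1}B\subset D\subset CB$ satisfies $D\approx\alpha D_k$ for some $k$ and some $\alpha\in\Gamma$.

For cocompact $\Gamma$, take balls of dyadic radius. For $\mathrm{SL}_3(\mathbb Z)$, this is Minkowski reduction, and the $D_k$ are boxes with dyadic sides. In general, $\Gamma$ is arithmetic by Margulis's theorem, and $\Gamma\backslash G/K$ is quasi-isometric to the Euclidean cone over a finite complex [JM, Le]. Its ball of radius $t$ about the base point is therefore covered by $O(t^C)$ balls of a fixed radius. This gives (F2).

For a vector $\xi$ in a boundary bimodule, let $\mu_\xi(Z)=\|1_Z\xi\|^2$ for $Z\subset\mathbb P^2$.

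**Proposition 4.1.** *Let $\xi$ be a unit vector supported on $W_0$. Suppose that $A\geq1$ and*
$$\mu_\xi(B(p,r))\le Ar^2\qquad(p\in\mathbb P^2,\ r\ge1/R).$$
*Let $(a,b)$ be a random pair taking finitely many values. Here $a\in\ell^2(\Gamma_R)$ has norm at most one, and $b$ is a contraction commuting with $\lambda(\Gamma)$ and with all $1_Z$, $Z\subset\mathbb P^2$. Suppose that $\mathbb E|\langle a,v\rangle|^2\le\delta\|v\|^2$ for all $v\in\ell^2\Gamma$. Then*
$$\mathbb E|\langle\lambda(a)\xi,b\xi\rangle|\lesssim A^3(\log R)^C\,\delta^{1/10}.$$

*Proof.* **Step 1: cutting group elements.** For $\gamma\in\Gamma_R$ and $p\in\mathbb P^2$, round the three numbers
$$|\gamma p|,\qquad\|\gamma\|/|\gamma p|,\qquad|\gamma p|\,\|\gamma^{-1}\|$$
down to powers of two, denoted $s,\ell,\ell'$. Then $1\le\ell,\ell'\le R$. Define
$$D(\gamma,p)=\operatorname{conv}\big(\pm p,\ \ell^{-1}B,\ (s/\ell')\gamma^{-1}B\big).$$
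Directly from the definition, $D=D(\gamma,p)$ satisfies
$$\ell^{-1}B\subset D\subset CB,\qquad \ell'^{-1}B\subset s^{-1}\gamma D\subset CB.\tag{4.1}$$

Let $e_1,e_2,e_3$ be right singular vectors of $\gamma$, in decreasing order of singular value. By (4.1), the norm $N$ with unit ball $D$ satisfies
$$N(v)\gtrsim\ell|v_1|+|v_3|,\qquad N(e_1)\le\ell,\qquad N(e_3)\lesssim1.$$
The triangle inequality then gives
$$N(v)\approx\ell|v_1|+N(e_2)|v_2|+|v_3|,\qquad 1\lesssim N(e_2)\le\ell.$$

The *type* of $(\gamma,p)$ consists of $s,\ell,\ell'$ and the dyadic size $\varepsilon$ of $1/N(e_2)$. There are $O((\log R)^4)$ types. Fix one. Let $S_\gamma$ be the set of $p$ for which $(\gamma,p)$ has this type, and let $\mathcal I=\{\gamma\in\Gamma_R:S_\gamma\ne\emptyset\}$. For each $\gamma\in\mathcal I$ there is a single ellipsoid $D_\gamma$, with semiaxes $1,\varepsilon,1/\ell$, such that $D(\gamma,p)\approx D_\gamma$ for all $p\in S_\gamma$.

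Put $v_\gamma=\lambda_\gamma1_{S_\gamma}$. The operator $\lambda(a)$ is the sum over types of $\sum_{\gamma\in\mathcal I}a_\gamma v_\gamma$, so it suffices to treat one type. Define positive matrices $Q,Q'$ on $\ell^2(\mathcal I)$ by
$$\langle Qa,a\rangle=\Big\|\sum a_\gamma v_\gamma\xi\Big\|^2,\qquad\langle Q'a,a\rangle=\Big\|\sum\overline{a_\gamma}v_\gamma^*\xi\Big\|^2.$$
Since $b$ commutes with all $v_\gamma$ and $v_\gamma^*$,
$$\Big|\Big\langle\sum a_\gamma v_\gamma\xi,b\xi\Big\rangle\Big|^2\le\min\big(\langle Qa,a\rangle,\langle Q'a,a\rangle\big).\tag{4.2}$$

**Step 2: the entries of $Q$ and $Q'$.** We claim that
$$Q(\gamma,\gamma')\ne0\Rightarrow\gamma D_\gamma\approx\gamma'D_{\gamma'},\qquad\sum_{\gamma'}|Q(\gamma,\gamma')|^2\lesssim\frac{A^2\log R}{\ell^2},\tag{4.3}$$
$$Q'(\gamma,\gamma')\ne0\Rightarrow D_\gamma\approx D_{\gamma'},\qquad\sum_{\gamma'}|Q'(\gamma,\gamma')|^2\lesssim\frac{A^2\log R}{\ell'^2}.\tag{4.4}$$
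Up to constants, the setup is preserved by the substitution
$$(\gamma,S_\gamma,D_\gamma,s,\ell,\ell')\mapsto(\gamma^{-1},\gamma S_\gamma,s^{-1}\gamma D_\gamma,s^{-1},\ell',\ell).$$
The argument below allows the middle semiaxis $\varepsilon$ to depend on $\gamma$. So it suffices to prove (4.3).

Fix $\gamma$ and put $g=\gamma'^{-1}\gamma$. If $w$ and $gw$ both lie in $W_0$ and $p=\pi(w)$, then the induced map $\bar g:\mathbb R^3/p\to\mathbb R^3/gp$ has dilatation at most a constant $C_1$. Let $E_g$ be the set of $p\in S_\gamma\cap g^{-1}S_{\gamma'}$ at which $\bar g$ has dilatation at most $C_1$. Comparing the spectral supports of $v_\gamma\xi$ and $v_{\gamma'}\xi$ in $W$ gives
$$|Q(\gamma,\gamma')|^2\le\mu_\xi(E_g)\,\mu_\xi(gE_g).\tag{4.5}$$

Let $p\in E_g$. The pairs $(\gamma,p)$ and $(\gamma',gp)$ have the same type, so $|gp|\approx1$. Since $\det g=1$, both $\bar g$ and its inverse are bounded. Hence
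$$gv=c\big(v+\varphi(v)p\big),\tag{4.6}$$
where $c$ lies in a fixed compact subset of $G$ and $\varphi$ is a linear form with $\varphi(p)=0$. In particular, $\|g\|\approx1+\|\varphi\|$.

Applying $\gamma'$ to (4.6) gives $\gamma v=\gamma'cv+\varphi(v)\gamma p$. Since $\|\gamma\|\approx\|\gamma'\|\approx s\ell$ and $|\gamma p|\approx s$, we get $\|\varphi\|\lesssim\ell$. By (4.6), it follows that $g(\ell^{-1}B)\subset CD(\gamma',gp)$. The other two pieces of $gD(\gamma,p)$ lie in $CD(\gamma',gp)$ by definition. Exchanging $\gamma$ and $\gamma'$ gives the reverse inclusion. Thus $gD_\gamma\approx D_{\gamma'}$, which is the first assertion of (4.3). Together with (4.1) and (4.6), it also gives
$$|\varphi|\lesssim1\quad\text{on }D_\gamma.\tag{4.7}$$

The unit vectors representing $S_\gamma$ lie in $CD_\gamma$. Covering by balls of radius $1/\ell$ therefore yields
$$\mu_\xi(S_\gamma)\lesssim A\varepsilon/\ell,\qquad\mu_\xi(S_{\gamma'}\cap B(q,r))\lesssim Ar/\ell\quad(r\gtrsim1/\ell).$$

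Consider the elements $g$ with $t\le\|g\|<2t$, where $t$ is dyadic and $1\le t\lesssim\ell$. By (4.6), $gB\subset CB+\mathbb R\,gp$ for each $p\in E_g$. So $gE_g$ lies within distance $O(1/t)$ of the direction of a longest vector of $gB$. Consequently
$$\mu_\xi(gE_g)\lesssim A/(t\ell).\tag{4.8}$$

Now fix $p\in S_\gamma$ and count these $g$ for which $p\in E_g$. The body $D_\gamma$ contains a vector at distance $\gtrsim\varepsilon$ from $\mathbb Rp$. By (4.7), the form $\varphi$ lies in a rectangle of size $O(t)\times O(1/\varepsilon)$ in the annihilator of $p$. If two such forms are within distance one, the corresponding elements have $g_1g_2^{-1}$ in a fixed compact set. Since $\Gamma$ is discrete, the count is $O(t/\varepsilon)$. Integrating over $p$ gives
$$\sum_{t\le\|g\|<2t}\mu_\xi(E_g)\lesssim\frac t\varepsilon\,\mu_\xi(S_\gamma)\lesssim\frac{At}{\ell}.$$
Combine this with (4.5) and (4.8), and sum over $t$. This proves (4.3).

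**Step 3: norm and trace bounds.** By (4.3) and (F1), each row of $Q$ has $O(\ell^2\log R)$ nonzero entries. Cauchy–Schwarz and the Schur test give $\|Q\|\lesssim A\log R$.

Let $\mathcal P$ be the set of pairs $(\gamma,\gamma')$ at which both $Q^2$ and $Q'^2$ have nonzero entries. Such pairs satisfy $D_\gamma\approx D_{\gamma'}$ and $\gamma D_\gamma\approx\gamma'D_{\gamma'}$. By (4.3), (4.4) and Cauchy–Schwarz,
$$\operatorname{Tr}(Q^2Q'^2)\lesssim A^4(\log R)^2(\ell\ell')^{-2}|\mathcal P|.$$

To count $\mathcal P$, take the bodies $D_k$ from (F2). For each $k$, choose a maximal set $\mathcal A_k\subset\Gamma$ such that no two bodies $\alpha D_k$, $\alpha\in\mathcal A_k$, are equivalent with constant $2$. By John's theorem and compactness, any given body is $\approx\alpha D_k$ for only $O(1)$ elements $\alpha\in\mathcal A_k$.

Given $(\gamma,\gamma')\in\mathcal P$, choose $k$ and $\alpha\in\mathcal A_k$ with $D_\gamma\approx\alpha D_k$. Put $\beta=\gamma\alpha$ and $\alpha'=\gamma'^{-1}\beta$. Then:

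- $\beta D_k\approx\gamma D_\gamma$ has eccentricity $O(\ell')$;
- $\alpha'D_k\approx D_{\gamma'}\approx\alpha D_k$ has eccentricity $O(\ell)$.

For fixed $k$, (F1) leaves $O((\ell\ell'\log R)^2)$ choices for $(\beta,\alpha')$. There are then $O(1)$ choices for $\alpha$. These data determine $(\gamma,\gamma')$. Hence
$$\operatorname{Tr}(Q^2Q'^2)\lesssim A^4(\log R)^C.\tag{4.9}$$

**Step 4: conclusion.** Let $P,P'$ be the spectral projections of $Q,Q'$ for $[\eta,\infty)$. Restrict $a$ to $\mathcal I$ and write
$$a=(1-P)a+(1-P')Pa+P'Pa.$$
Applying (4.2) to each summand gives
$$\Big|\Big\langle\sum a_\gamma v_\gamma\xi,b\xi\Big\rangle\Big|\le2\eta^{1/2}+\|Q\|^{1/2}\|P'Pa\|.$$
Moreover,
$$\mathbb E\|P'Pa\|^2\le\delta\operatorname{Tr}(PP')\le\delta\eta^{-4}\operatorname{Tr}(Q^2Q'^2).$$
Take $\eta=\delta^{1/5}$, use (4.9), and sum over types. ∎

Call a vector $\xi$ *good* if it is supported on a compact subset of $W$ and, for some sequence $R_j\to\infty$,
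$$\sup_p\mu_\xi(B(p,1/R_j))\le R_j^{-2+o(1)}.$$
By covering larger balls, a good unit vector satisfies the hypothesis of Proposition 4.1 with $R=R_j$ and $A=R_j^{o(1)}$.

**Corollary 4.2.** *Suppose that good vectors span a dense subspace of a boundary bimodule. Then, for all contractions $x_1,\dots,x_r\in L\Gamma$ and every binormal vector $\zeta$,*
$$\operatorname{Re}\frac1r\sum_i\langle x_i\zeta,\zeta x_i\rangle\le\kappa(x)^{1/10}\|\zeta\|^2.$$

*Proof.* First let $a_i,b_i\in\mathbb C\Gamma$ be contractions in $C^*_r\Gamma$, with all $a_i$ supported in $\Gamma_{R_0}$. Consider the self-adjoint operator
$$T\xi=\frac1{2r}\sum_i(a_i\xi b_i^*+a_i^*\xi b_i).$$
Expanding the power gives $\langle T^n\xi,\xi\rangle=\mathbb E\langle a_w\xi,\xi b_w\rangle$, where $w$ is a uniformly random word of length $n$ in $2r$ letters. Each $a_w$ is supported in $\Gamma_{R_0^n}$ and has $\ell^2$-norm at most one. The covariance matrix of $a_w$, viewed as a vector in $\ell^2\Gamma\otimes\overline{\ell^2\Gamma}$, is
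$$\Big(\operatorname{Re}\frac1r\sum_i a_i\otimes\overline{a_i}\Big)^n(\delta_e\otimes\overline{\delta_e}).$$
Its Hilbert–Schmidt norm, and hence its operator norm, is at most $\kappa(a)^n$.

Let $\xi$ be good, and let $n_j$ be the largest even integer with $R_0^{n_j}\le R_j$. Proposition 4.1 gives
$$\langle T^{n_j}\xi,\xi\rangle\le2^{o(n_j)}\kappa(a)^{n_j/10}.$$
So the spectral measure of $T$ at $\xi$ is supported in $[-\kappa(a)^{1/10},\kappa(a)^{1/10}]$. By density, $\|T\|\le\kappa(a)^{1/10}$. By norm continuity, this bound holds for all contractions $a_i,b_i\in C^*_r\Gamma$.

The algebra $C^*_r\Gamma$ is exact, hence locally reflexive [BO, Chapter 9]. So there is a net of complete contractions $\varphi_\iota:\operatorname{span}\{x_i\}\to C^*_r\Gamma$ with $\varphi_\iota(x_i)\to x_i$ ultraweakly in $L\Gamma$. For $a_i=\varphi_\iota(x_i)$ we have $\kappa(a)\le\kappa(x)$. Therefore
$$\operatorname{Re}\frac1r\sum_i\langle\varphi_\iota(x_i)\zeta,\zeta b_i\rangle\le\kappa(x)^{1/10}\|\zeta\|^2.$$
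Since $\zeta$ is binormal, we may take the limit in $\iota$. We then let $b_i\to x_i$ using Kaplansky's density theorem. ∎

## 5. Proofs of Theorem A and Corollary B

**Lemma 5.1.** *Let $\Sigma<\mathrm{SL}_3(\mathbb R)$ be a discrete group fixing a point or a line of $\mathbb P^2$. If $\Sigma$ does not contain $\mathbb Z\times\mathbb F_2$, then $\Sigma\in\mathcal S$.*

*Proof.* We may assume that $\Sigma$ is nonamenable. The stabilizer of a point or line is $U\rtimes\mathrm{GL}_2(\mathbb R)$, where $U\cong\mathbb R^2$ and the action on $U$ is faithful. By [Sa], membership in $\mathcal S$ is unaffected by passing to finite-index subgroups or to quotients by finite normal subgroups.

Suppose that $\Sigma\cap U\ne1$. The image of $\Sigma$ in $\mathrm{GL}(U)$ is nonamenable, so it preserves no line. Hence $\Sigma\cap U$ is a lattice in $U$, and $\Sigma/(\Sigma\cap U)$ embeds in $\mathrm{GL}_2(\mathbb Z)$. The extension splits over a free subgroup of finite index. Thus a finite-index subgroup of $\Sigma$ embeds in $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$, which belongs to $\mathcal S$ by [Oz3].

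Suppose that $\Sigma\cap U=1$. The kernel of $\Sigma\to\mathrm{PGL}_2(\mathbb R)$ is then central and embeds in $\mathbb R^\times$. By the Tits alternative, $\Sigma$ contains $\mathbb F_2$. The hypothesis therefore forces the kernel to be finite.

By Auslander's theorem [Rag, Theorem 8.24], the image of a discrete group modulo a closed connected solvable normal subgroup has closure with solvable identity component. Here this component is normalized by a nonamenable subgroup of $\mathrm{PGL}_2(\mathbb R)$, so it is trivial. Thus the image of $\Sigma$ is discrete, and $\Sigma\in\mathcal S$. ∎

*Proof of Theorem A.* A subgroup $\mathbb Z\times\mathbb F_2$ clearly prevents solidity. Assume that there is no such subgroup, and suppose that $M=L\Gamma$ is not solid. Then there is a diffuse abelian subalgebra $A\subset M$ such that $N=A'\cap M$ is nonamenable.

By Haagerup's criterion [Ha, Lemma 2.2], a finite von Neumann algebra is amenable exactly when $\kappa(x)=1$ for every tuple of unitaries in every nonzero direct summand. So there are a nonzero central projection $z\in N$ and unitaries $x_1,\dots,x_r\in Nz$ with $\kappa(x)<1$. The same criterion shows that $Nz$ has no amenable summand.

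Choose unitaries $u_n\in A$ tending weakly to zero, and put
$$\zeta=(zu_n\delta_e)_n\in(\ell^2\Gamma)^{\mathcal U}.$$
This vector is nonzero and binormal. It satisfies $z\zeta=\zeta$, and $x\zeta=\zeta x$ for $x\in N$. Let $\mathcal H$ be the separable boundary bimodule that it generates.

If $Z\subset\mathcal Y$ is an invariant Borel set, then $1_Z$ commutes with both actions. Thus $\zeta_Z=1_Z\zeta$ is binormal and $N$-central, and
$$\frac1r\sum_i\langle x_i\zeta_Z,\zeta_Zx_i\rangle=\|\zeta_Z\|^2.\tag{5.1}$$

The component of $\zeta$ on $W_\Delta=G/K$ vanishes, because $\Gamma$ is discrete and $zu_n\to0$ weakly. The component over $\mathcal F$ vanishes by (5.1) and Lemma 2.2. Applying the automorphism $g\mapsto(g^{T})^{-1}$ if necessary, we may assume that $\zeta_{\mathbb P^2}\ne0$.

Let $\mu$ be a probability measure on $\mathbb P^2$ with the same null sets as $Z\mapsto1_Z$ on $\mathcal H$. It is quasi-invariant. Apply Theorem 3.1 to its nonatomic part, if this is nonzero, and remove the atoms from $Z_1$ and $Z_2$.

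On $1_{Z_1}\mathcal H$, the equivariant map $Z_1\to\operatorname{Prob}(\mathcal F)$ gives a map $\Phi$ as in Lemma 2.2. Hence $\zeta_{Z_1}=0$.

Good vectors are dense in $1_{Z_2}\mathcal H$. Indeed, given $\xi$, cut it down to a set on which $d\mu_\xi/d\mu$ is bounded and the convergence in Theorem 3.1(2) is uniform. Then cut it down to a compact subset of $W$, and take $R_j=2/r_j$. By Egorov's theorem, the error can be made arbitrarily small. Corollary 4.2 and (5.1) now give $\zeta_{Z_2}=0$.

Consequently there is a point $p$ with $e\zeta\ne0$, where $e=1_{\{p\}}$. Replace $\zeta$ by $\zeta_{\Gamma p}$, and let $\Sigma$ be the stabilizer of $p$ in $\Gamma$.

If $\eta$ is left normal, then so is $e\eta$. Indeed, its coefficient function vanishes off $\Sigma$, and on $\mathbb C\Sigma$ its functional is dominated by that of $\eta$. By normality, $exe=E_{L\Sigma}(x)e$ on left normal vectors, for all $x\in M$. For every unitary $y\in Nz$ we obtain
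$$\|e\zeta\|=\|(e\zeta)y\|=\|ey\zeta\|=\Big\|\sum_{\gamma\in\Gamma/\Sigma}E_{L\Sigma}(y\lambda_\gamma)\,e\lambda_\gamma^*\zeta\Big\|.$$
The series converges uniformly in $y$, since $\zeta=\sum\lambda_\gamma e\lambda_\gamma^*\zeta$. So there is no sequence of unitaries $y_n\in Nz$ with $\|E_{L\Sigma}(y_n\lambda_\gamma)\|_2\to0$ for all $\gamma$.

By Popa's intertwining theorem [Po, Theorem 2.1 and Corollary 2.3], a nonzero corner of $Nz$ embeds normally in a corner of $L\Sigma$. Its image is nonamenable. It also has diffuse center, because $A$ is central in $N$. In particular, $\Sigma$ is infinite and $L\Sigma$ is diffuse. Adding to this center a diffuse abelian subalgebra of the complementary corner shows that $L\Sigma$ is not solid. This contradicts Lemma 5.1 and Ozawa's theorem.

It remains to check that $\mathrm{SL}_3(\mathbb Z)$ does not contain $\mathbb Z\times\mathbb F_2$. Let $\gamma$ have infinite order. If its eigenvalues are distinct, its centralizer is abelian. Otherwise its eigenvalues are rational, hence equal to $\pm1$. Then $\gamma^2$ is a nontrivial unipotent, and its centralizer in $\mathrm{SL}_3(\mathbb R)$ is solvable. ∎

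*Proof of Corollary B.* We use two standard constructions of cocompact lattices [Mo, Chapter 6].

Let $\Gamma_1$ be the group of norm one units in an order of a central division algebra of degree three over $\mathbb Q$. The centralizer of a noncentral element of this algebra is a field. So $L\Gamma_1$ is solid by Theorem A.

Let $E=\mathbb Q(2^{1/4})$, let $\sigma$ be its nontrivial automorphism over $\mathbb Q(\sqrt2)$, and put
$$\Gamma_2=\{g\in\mathrm{SL}_3(\mathcal O_E):\sigma(g)^Tg=1\}.$$
At the two real places of $\mathbb Q(\sqrt2)$, this unitary group becomes $\mathrm{SL}_3(\mathbb R)$ and $\mathrm{SU}(3)$. Thus $\Gamma_2$ is a cocompact lattice in $\mathrm{SL}_3(\mathbb R)$. For the same reason, its upper left $2\times2$ subgroup is a lattice in $\mathrm{SL}_2(\mathbb R)$, and so contains $\mathbb F_2$.

The unit groups of $E$ and $\mathbb Q(\sqrt2)$ have ranks two and one. So there is a unit $u$ of infinite order with $u\sigma(u)=1$. The element $\operatorname{diag}(u,u,u^{-2})\in\Gamma_2$ commutes with this copy of $\mathbb F_2$. Hence $L\Gamma_2$ is not solid.

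Finally, cocompact lattices in the same connected Lie group are measure equivalent and quasi-isometric. ∎

## 6. Proof of Theorem C

The algebra $M_k(L\Lambda)$ is a corner of $L(\Lambda\times F)$ for a suitable finite group $F$. Multiplying $H$ by a compact group does not change its real rank. So we may assume that we have a nonzero homomorphism $\theta:C^*_r\Gamma\to M=L\Lambda$. Put $q=\theta(1)$.

We use the notation of Section 2 for $H$. Let $\overline X_j=\bigcup_{|I|\le j}W_I$, which is a closed set.

Let $\Omega=G/\Gamma$, with its invariant probability measure. Choose a Borel section $s:\Omega\to G$, and define a cocycle $c:G\times\Omega\to\Gamma$ by $gs(x)=s(gx)c(g,x)$. Put
$$U_g(x)=\theta(c(g,x)),\qquad U_g\in\mathcal M:=L^\infty(\Omega)\,\overline\otimes\,M.$$
Then $U_{gh}(x)=U_g(hx)U_h(x)$, and $\|U_g-q\|_2\to0$ as $g\to e$. Regard $U_g$ as a vector in $L^2(\Omega)\otimes\ell^2\Lambda$, and let $\nu_g$ be its spectral measure on $\overline X$. Its mass is $\tau(q)>0$.

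**Proposition 6.1.** *Let $S<G$ be a closed connected noncompact simple subgroup with finite center. Let $(g_n)$ be a sequence in $G$ centralizing $S$, and suppose that every limit point of $\nu_{g_n}$ is supported on $\overline X_j$. Then $j\ge1$. Moreover, if $h_k\to\infty$ in $S$, there are indices $n_k$ such that every limit point of $\nu_{h_kg_{n_k}}$ is supported on $\overline X_{j-1}$.*

*Proof.* **Step 1: the ultrapower.** Let $\mathcal H=(L^2(\Omega)\otimes\ell^2\Lambda)^{\mathcal U}$. For $f\in L^\infty(\Omega)$, let $f^l$ and $f^r$ act in the $n$th coordinate as multiplication by $f(g_nx)$ and $f(x)$, respectively. For $h\in S$, let $(T_h\xi)(x)=\xi(h^{-1}x)$.

All these operators commute with $\lambda$, $\rho$ and $C(\overline X)$. Since $g_n$ centralizes $S$, the operator $T_h$ implements translation by $h$ on both copies of $L^\infty(\Omega)$.

The operators $f^l,\lambda$ define a left action of $\mathcal M$ on their normal part. The operators $f^r,\rho$ define a right action on theirs. Extend both actions by zero. They commute with each other, and $T_h$ preserves both normal parts. Let $L_h$ and $R_h$ be the left and right actions of $U_h$.

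The vector $u=(U_{g_n})_n$ is normal for both actions, and $\mathcal M$ acts on it coordinatewise. The cocycle identity gives
$$u_h:=(U_{hg_n})_n=L_hu=R_hT_h^{-1}u.\tag{6.1}$$
The spectral measure of $u_h$ is $\nu^h=\lim_{\mathcal U}\nu_{hg_n}$. It is supported on $\overline X_j$, because the corresponding spectral projection commutes with $L_h$.

**Step 2: adjoining a full flag.** For $y\in\mathcal Y$, let $L^2(\mathcal F_y)$ be the Hilbert space of half-densities on $\mathcal F_y$. The group $H$ acts unitarily on this field of Hilbert spaces. Form the fiberwise tensor product
$$\mathcal K=\int_{\mathcal Y}^\oplus\mathcal H_y\otimes L^2(\mathcal F_y).$$
Formally, choose Borel orthonormal bases of the spaces $L^2(\mathcal F_y)$ and apply Borel functional calculus to matrix entries. This requires no separability of $\mathcal H$.

Let $\lambda$ act diagonally on $\mathcal K$, and let $C(\mathcal F)$ act by multiplication on the second factor. This is a covariant pair, so it generates an injective algebra $\mathcal R$. The operators $\rho,f^l,f^r,T_h$ act on the first factor and commute with $\mathcal R$. Define the two actions of $\mathcal M$, and the operators $L_h,R_h$, on $\mathcal K$ as before.

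Let $w_0(y)$ be the probability measure on $\mathcal F_y$ invariant under the stabilizer of $y$ in $K$. Using the spectral variable $w\in\overline X$, define isometries $\mathcal H\to\mathcal K$ by
$$V\xi=\xi\otimes\sqrt w,\qquad V_0\xi=\xi\otimes\sqrt{w_0(\pi(w))}.$$
Both intertwine $f^l,f^r,T_h$. In addition, $V$ intertwines $\lambda$ and $V_0$ intertwines $\rho$. The operator $V_0^*V$ is multiplication by
$$\Xi(w)=\big\langle\sqrt w,\sqrt{w_0(\pi(w))}\big\rangle.$$
This function is strictly positive and continuous on each $W_I$. It equals one on $W_\emptyset$.

Let $z_l,z_r$ be the left and right actions of $q$ on $\mathcal K$, and put $z=z_lz_r$. By the cocycle identity,
$$\Pi_h=T_hL_hR_h^*$$
defines a unitary representation of the abstract group $S$ on $z\mathcal K$. We have $z_lVu_h=Vu_h$ and $z_rV_0u_h=V_0u_h$. Hence (6.1) gives
$$\langle\Pi_hzVu,zV_0u\rangle=\langle zVu_h,zV_0u_h\rangle=\langle Vu_h,V_0u_h\rangle=\int\Xi\,d\nu^h.\tag{6.2}$$

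Also by (6.1), $\Pi_hzVu=R_{h^{-1}}zVR_{h^{-1}}^*u$. By normality, this tends to $zVu$ as $h\to e$. So $\Pi$ is strongly continuous on the cyclic subspace of $zVu$.

**Step 3: $\Pi$ has no invariant vector.** Let $\iota:M\to\mathcal R$ be the normal part of $\lambda$. The algebra $\iota(q)\mathcal R\iota(q)$ is injective. So $\iota\circ\theta$ extends to a unital completely positive map from $B(\ell^2\Gamma)$ to this algebra. The extension is $C^*_r\Gamma$-bimodular.

Let $Y$ be the full flag manifold of $G$. Composing with an orbit map $C(Y)\to\ell^\infty\Gamma$ gives a $\Gamma$-equivariant unital completely positive map
$$\Phi:C(Y)\to\iota(q)\mathcal R\iota(q).$$

Suppose that $\zeta\in z\mathcal K$ is an invariant unit vector. The formula
$$\int f\otimes\varphi\,d\psi=\langle f^l\Phi(\varphi)\zeta,\zeta\rangle$$
is positive, and it is normal in $f$. It therefore defines a probability measure $\psi$ on $\Omega\times Y$.

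The range of $\Phi$ commutes with $T_h$ and $R_h$, and
$$L_h\zeta=\sum_{\gamma\in\Gamma}1^l_{\{c(h,\cdot)=\gamma\}}\,\iota(\theta(\gamma))\zeta.$$
Substituting $\Pi_h\zeta$ for $\zeta$ shows that $\psi$ is invariant under $(x,y)\mapsto(hx,c(h,x)y)$. Its image under $(x,y)\mapsto s(x)y$ is thus an $S$-invariant probability measure on $Y$. This is impossible, because the stabilizer in $G$ of a probability measure on $Y$ is amenable, by a theorem of Moore [Zi, Chapter 3].

**Step 4: decay.** By the Howe–Moore theorem [Zi, Chapter 2], the matrix coefficients of a continuous unitary representation of $S$ without invariant vectors vanish at infinity. So (6.2) gives
$$\int\Xi\,d\nu^h\to0\qquad(h\to\infty\text{ in }S).$$
If $j=0$, the integral is constantly $\tau(q)$. Hence $j\ge1$.

Let $C\subset\overline X\setminus\overline X_{j-1}$ be compact. Then $C\cap\overline X_j$ is a finite union of compact subsets of the strata $W_I$ with $|I|=j$. The function $\Xi$ is bounded away from zero there, so $\nu^{h_k}(C)\to0$. Finally, choose $n_k$ so that $\nu_{h_kg_{n_k}}$ is within $1/k$ of $\nu^{h_k}$ in a metric for weak convergence. ∎

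*Proof of Theorem C.* Let $r=\operatorname{rank}_{\mathbb R}G$. Delete end vertices from the restricted Dynkin diagram of $G$ one at a time, and take the noncompact simple factor of each resulting Levi subgroup. This gives closed connected noncompact simple subgroups with finite center,
$$G=S_1\supset S_2\supset\dots\supset S_r.$$
For $i<r$, the centralizer of $S_{i+1}$ in $S_i$ is noncompact, since it contains the split center of a proper Levi subgroup.

Start with $g_n=e$ and $j=\operatorname{rank}_{\mathbb R}H$. For $i=1,\dots,r-1$, apply Proposition 6.1 to $S_i$, choosing $h_k\to\infty$ in the centralizer of $S_{i+1}$. Each application produces a sequence centralizing $S_{i+1}$ and lowers $j$ by one. A last application, to $S_r$, gives
$$\operatorname{rank}_{\mathbb R}H-(r-1)\ge1.\qquad ∎$$
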